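\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\osf}{\omega_{\rm sf}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Weierstrass limits and bubbling of K3 surfaces]
{Weierstrass limits and the bubble trees \\ of collapsing K3 surfaces}
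\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pointed Gromov--Hausdorff limits, at all base points and all scales, of an arbitrary sequence of hyperK\"ahler K3 surfaces. They are read off from the periods and from rescaled limits of the Weierstrass equation of the elliptic fibration with smallest fibers. Limits which are rational elliptic surfaces give the ALG, ALG$^*$, ALH and ALH$^*$ bubbles. Limits with nodal general fiber give the ALF bubbles, whose scale is fixed by the logarithm of the discriminant. Root subsystems give the ALE bubbles. This describes the bubble trees asked for by Sun and Zhang.

The main tool is an integral comparison of the Ricci-flat and semi-flat metrics, with one constant for all elliptic K3 surfaces. As an application we compute the maximal curvature and the injectivity radius of every K3 metric up to universal factors.
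\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper attaches to a degenerating sequence of hyperK\"ahler K3 surfaces finitely many algebraic surfaces, its {\it Weierstrass limits} with singular fibers. We show that these surfaces and the periods determine all the gravitational instantons which bubble off, and the scales at which they appear.

Let $(X,g)$ be a K3 surface with hyperK\"ahler triple $(\omega_1,\omega_2,\omega_3)$, and let $P\colon H_2(X,\Z)\to\R^3$ be its periods. Choose a nonzero isotropic class $e$ with $|P(e)|$ minimal. After scaling and hyperK\"ahler rotation, $P(e)=(1,0,0)$, and we then call $X$ {\it normalized}. The class $e$ is the fiber class of an elliptic fibration $\pi\colon X\to\PP^1$. In a coordinate $s$ on $\PP^1$, the Jacobian of $\pi$ has a unique equation
\[
y^2=4x^3-g_8(s)x-g_{12}(s)
\]
for which $ds\wedge dx/y$ corresponds to $\omega_2+\sqrt{-1}\,\omega_3$. By the Torelli theorem, it depends only on the class of that form in $(e^\perp/e)\otimes\C$, up to the choice of $s$. Put $\Delta=g_8^3-27g_{12}^2$.

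A Weierstrass limit $W$ of a sequence $X_i$ is a nonzero limit $(G_8,G_{12})$ of these equations, in coordinates $s_i$ which may vary with $i$. We call it {\it elliptic} if $G_8^3\ne27G_{12}^2$ and {\it nodal} otherwise. We set
\begin{equation}\label{T.def}
T_i=1\ \ (W\text{ elliptic}),\qquad
T_i=\frac1{2\pi}\log\frac1{\|\Delta_i\|}\ \ (W\text{ nodal}),
\end{equation}
where $\|\Delta_i\|$ is the largest absolute value of a coefficient.

\begin{Thm}\label{main}
Let $(X_i,g_i)$ be normalized K3 surfaces with $\vol(X_i)\to\infty$, and let $x_i\in X_i$ and $r_i>0$ be arbitrary. After passing to a subsequence, $x_i$ lies over a Weierstrass limit $W$ (Definition \ref{W.def}), and the pointed limit of $(X_i,r_i^{-2}g_i,x_i)$ is as follows.
\begin{enumerate}[\rm(i)]
\item If $r_i\gg T_i^{1/2}$, it is the limit of the bases $\PP^1$ with their rescaled McLean metrics. This also holds for the renormalized measures.

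\item If $W$ is elliptic and $r_i=1$, it is a crepant partial resolution of $W$. Its metric is the unique one, up to fiberwise translation, which has the limiting periods and is asymptotically semi-flat in the sense of Proposition \ref{unique}. Unless it is flat, it is ALH, ALH$^*$, ALG$^*$ or ALG according as the fiber of $W$ at infinity is $I_0$, $I_b$, $I_b^*$ $(b\ge1)$ or another Kodaira fiber.

\item If $W$ is nodal, it is a flat $3$-orbifold over the base of $W$ for $r_i=T_i^{1/2}$, and it is $\R^3$ or $\R^3/\pm1$ for $T_i^{-1/2}\ll r_i\ll T_i^{1/2}$. For $r_i=T_i^{-1/2}$ it is an ALF orbifold whose circle at infinity has length $1$. The ALF orbifolds which occur, and their parameters, are given by the periods as in Theorem \ref{ALF}.

\item If $r_i\ll T_i^{-1/2}$, it is a flat cone or an ALE orbifold. The ALE orbifolds which occur are given by root subsystems as in Proposition \ref{ALE}.
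\end{enumerate}
Non-flat four-dimensional limits occur only over the Weierstrass limits which contain limits of singular fibers. Up to equivalence there are at most $24$ of these.
\end{Thm}

No polarization, genericity or algebraicity is assumed. If the normalized volumes are bounded, there is no collapsing and Proposition \ref{ALE} alone gives all the bubbles.

Since every sequence is covered, we get estimates valid on the whole moduli space. Let $T(X)$ be the number attached to the Weierstrass equation in \eqref{Tb}. Along a sequence, it is comparable to the largest $T_i$. A {\it root} is a class of square $-2$.

\begin{Thm}\label{curv}
For every normalized K3 surface, with universal implied constants,
\[
\max_X|\Rm|\ \asymp\ \inj(X)^{-2}\ \asymp\
\max\Bigl\{T(X),\ \max_{\delta\ {\rm root}}|P(\delta)|^{-1}\Bigr\}.
\]
In particular, hyperK\"ahler metrics on the K3 manifold with $|\Rm|\le1$ have injectivity radius bounded below by a universal constant.
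\end{Thm}

\subsubsection*{Background of this work}
Odaka and Oshima \cite{OO} conjectured that the limit at the scale of the diameter is determined by the periods, and they used the elliptic fibrations of isotropic classes to study it. Sun and Zhang \cite{SZ} classified these limits and the ends of gravitational instantons. Ouyang and Tian \cite{OT} then proved the conjecture. For collapse to an interval, Honda, Sun and Zhang \cite{HSZ} showed that the limit measure has a piecewise linear density. Odaka \cite{Od} obtained such a function from the Newton polygon of $\Delta$, and suggested that his analysis of Weierstrass equations should also serve at other scales. That suggestion is our starting point.

Less was known below the scale of the diameter. The gluing constructions \cite{GW,Fos,CC3,HSVZ,CVZ} produce particular bubbles in particular regions of the moduli space. In \cite[\S7]{SZ}, Sun and Zhang restrict the types which can occur, and they raise the problem of describing all the bubble trees. For non-collapsing polarized families this was done by Tazoe \cite{Taz}, confirming a conjecture of de Borbon and Spotti \cite{dBS}.

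\subsubsection*{Comparison and Organization}
We do not construct approximate K3 metrics. Instead we average the Ricci-flat K\"ahler form over fiberwise translations. The Dirichlet energy, along the fibers, of the resulting potential is subharmonic on the base, and its poles are controlled by the Euler number $24$. This gives the uniform estimate of Theorem \ref{key}. Part 1 proves it, constructs the Weierstrass limits, and lists the results which we quote. The most substantial of these are from \cite{CT} and \cite{SZ}.

Part 2 proves Theorems \ref{main} and \ref{curv}. Items (ii) and (iii) are the main content. At the scale of the diameter, item (i) overlaps with \cite{OT}, and item (iv) has the same form as the result of \cite{Taz}. In the last section we return to the degenerations of \cite{Od} and identify the bubbles over its surfaces of types $\mathbb A$, $\mathbb D$ and $\mathbb E$.

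We pass to subsequences freely. For positive sequences, $a_i\ll b_i$ means $a_i/b_i\to0$, and $a_i\asymp b_i$ means that both ratios are bounded.

\part{Weierstrass limits and a uniform estimate}

\section{The shortest elliptic fibration and its limits}

\subsection{The shortest elliptic fibration}
Our convention is $\omega_a\wedge\omega_b=2\delta_{ab}\,d\!\vol$. The quadratic form
\[
\|v\|^2=|P(v)|^2/\vol(X)-v^2
\]
on $H_2(X,\R)$ is positive definite and satisfies $\|v\|^2\ge|v^2|$. So $|P|$ attains a positive minimum on the nonzero isotropic integral classes. For normalized $X$ we write $\omega=\omega_1$ and $\Omega=\omega_2+\sqrt{-1}\,\omega_3$.

\begin{Lem}\label{short}
If $X$ is normalized, then $e$ is the fiber class of an elliptic fibration, and $\vol(X)$ is bounded below by a universal positive constant. A normalized sequence of bounded volume subconverges to a compact orbifold.
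\end{Lem}

\begin{proof}
The class $e$ is primitive and of type $(1,1)$, and it lies in the closure of the positive cone. Suppose $e\cdot C<0$ for an irreducible curve $C$. Then $C^2=-2$, and $e+(e\cdot C)C$ is an isotropic $(1,1)$-class of smaller positive area. This contradicts minimality. Hence $e$ is nef and defines an elliptic fibration \cite[Chapters 2, 17]{Huy}.

Every nonzero integral class has $\|v\|^2\ge\min\{2,1/\vol(X)\}$. If the volumes are bounded above, Mahler's criterion shows that the periods stay in a compact part of the period space modulo $O(H_2(X,\Z))$. There, some isotropic class has bounded norm, so the volumes are bounded below. The orbifold convergence is then \cite{And92}.
\end{proof}

The integrals of $\Omega$ over the $1$-cycles of a smooth fiber $F_b$ form a lattice in $T_b^*\PP^1$, and $g_8$ and $g_{12}$ are its Eisenstein series. Thus $g_8\,\partial_s^4$ and $g_{12}\,\partial_s^6$ are intrinsic tensors. Write $g_8=\sum a_js^j$ and $g_{12}=\sum b_js^j$. The substitution $s=\rho s'$ acts by
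\begin{equation}\label{zoom}
a_j\mapsto\rho^{j-4}a_j,\qquad b_j\mapsto\rho^{j-6}b_j.
\end{equation}
A point where the two polynomials vanish to orders at least $4$ and $6$ is {\it non-minimal}. The equation of a K3 surface has no such point, and the order of $\Delta$ at $b$ is the Euler number of $F_b$.

Let $\tau(b)$ be the modulus of $F_b$ in the standard fundamental domain. The {\it McLean metric} $g_B$ is the conformal metric on $\PP^1$ with area form $\pi_*d\!\vol$. We also use
\[
h=(|g_8|^3+|g_{12}|^2)^{-1/6}|ds|^2 .
\]
The shortest period is comparable to $(|g_8|^3+|g_{12}|^2)^{-1/12}$. So $g_B\asymp\im\tau\cdot h$, with universal constants. Put
\begin{equation}\label{Tb}
T(b)=\max\{1,\ \Area_{g_B}B_h(b,1)\},\qquad T(X)=\max_{\Delta(b)=0}T(b).
\end{equation}

\subsection{Weierstrass limits}

\begin{Def}\label{W.def}
A {\it Weierstrass limit} $W$ of a normalized sequence $X_i$ is a choice of coordinates $s_i$ in which $(g_8,g_{12})$ converges to a pair $(G_8,G_{12})\neq(0,0)$, and $\Delta_i/\|\Delta_i\|$ converges to a form $\Delta_W$ of degree $24$. Its {\it base} $B_W$ is $\PP^1$ minus the non-minimal points of $(G_8,G_{12})$. Points $x_i\in X_i$ {\it lie over} $W$ if $s_i(\pi_i(x_i))$ stays in a compact subset of $B_W$. We use the same term for points of the bases.
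\end{Def}

The base is $\PP^1$, $\C$ or $\C^*$. A nodal limit has the form $(3Q^2,Q^3)$ for a binary quartic $Q$, and its non-minimal points are the multiple zeros of $Q$. Let $B_W^\circ\subset B_W$ be the complement of the zeros of $\Delta_W$ and, in the nodal case, of $Q$. Since $j=1728g_8^3/\Delta$, on compact subsets of $B^\circ_W$ we have
\begin{equation}\label{tauT}
\im\tau=T_i+O(1).
\end{equation}
In the nodal case we write $\gamma$ for the vanishing cycle, which is the shortest cycle of these fibers.

\begin{Lem}\label{exist}
Every sequence of points $b_i\in\PP^1$ has a subsequence lying over a Weierstrass limit.
\end{Lem}

\begin{proof}
Our pairs are stable for $SL(2)$, and a pair is semistable exactly when no point has orders of vanishing greater than both $4$ and $6$ \cite{Mir}. Choose coordinates minimizing $N_i=\|g_8\|^{1/4}+\|g_{12}\|^{1/6}$, for $SU(2)$-invariant norms. Then $(N_i^{-4}g_8,N_i^{-6}g_{12})$ converges to a semistable pair $G$. We claim that $N_i$ is bounded.

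Suppose $G$ is stable with nonzero discriminant. Then it defines a K3 surface and $\vol(X_i)\asymp N_i^{-2}$, so Lemma \ref{short} gives the claim.

Otherwise there are two possibilities. The first is that $G=(3Q^2,Q^3)$ with $Q$ square-free. We then take a loop enclosing two zeros of $Q$, and the vanishing cycle over it. The second is that $G=(as^4+\cdots,\ bs^6+\cdots)$ near some point, with $(a,b)\ne(0,0)$. We then take a small loop about this point and a cycle on the curve $y^2=4x^3-ax-b$, namely the vanishing cycle if that curve is nodal.

In both cases the cycle is invariant along the loop and sweeps out a torus with nonzero period. Move the loop slightly off the discriminant. We get a class $e'\in H_2(X_i,\Z)$ with $e'^2=e'\cdot e=0$ and $|\Omega(e')|\asymp N_i^{-1}$. Adding a multiple of $e$, we may assume $|\omega(e')|\le\frac12$. The minimality of $e$ gives $|P(e')|\ge1$, so $N_i$ is bounded.

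Now move $b_i$ to $s=0$ by $SU(2)$. Let $L_i>0$ be the largest of the $|a_j|$ with $j<4$ and the $|b_j|$ with $j<6$. If $L_i<1$, apply \eqref{zoom} with $\rho<1$ to make $L_i=1$. The other coefficients do not increase. So we obtain a limit, and $0$ is a minimal point of it.
\end{proof}

\begin{Lem}\label{base}
Let $W$ be a Weierstrass limit. For the metrics $h_i$ and $T_i^{-1}g_{B,i}$, each compact subset of $B_W$ has bounded diameter and area. Each neighborhood of a non-minimal point has unbounded area, and a sequence leaving all compact subsets of $B_W$ goes to infinite distance. If $b_i$ lies over $W$, then $T(b_i)\asymp T_i$.
\end{Lem}

\begin{proof}
Near a point of $B_W$, either $g_8$ has at most three zeros or $g_{12}$ has at most five. So the length element of $h_i$ is bounded by
\[
C\prod_{k\le3}|s-c_k|^{-1/4}\,|ds|\quad\text{or}\quad C\prod_{k\le5}|s-c_k|^{-1/6}\,|ds|.
\]
Also $\im\tau\le C(T_i+\sum\log^+|s-d_k|^{-1})$, where the $d_k$ are the zeros of $\Delta_i$. These bounds are uniformly integrable along segments, and their squares are uniformly integrable over discs. Near a non-minimal point $s=0$, the limit of $h_i$ dominates $c|ds/s|^2$. Together with \eqref{tauT}, this gives all the assertions.
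\end{proof}

Thus two sequences lie over a common limit exactly when their $h_i$-distance is bounded. We call two limits {\it equivalent} if the same sequences lie over them. Applying Lemma \ref{exist} to the zeros of $\Delta_i$, we get at most $24$ inequivalent limits whose bases contain all these zeros. If $\vol(X_i)\to\infty$, an elliptic limit has base $\C$ or $\C^*$.

\section{Review of collapsing theory}\label{review}

We list the results which we quote. A {\it limit} is a pointed Gromov--Hausdorff limit of rescaled hyperK\"ahler K3 surfaces. Its dimension means the essential dimension of \cite{CN}, which is lower semicontinuous under convergence \cite{Kit}.

\smallskip\noindent
{\bf (F1)} There are universal $\epsilon_0$ and $C$ such that, on a Ricci-flat $4$-manifold, $\int_{B(x,r)}|\Rm|^2\le\epsilon_0$ implies $|\Rm|\le Cr^{-2}$ on $B(x,r/2)$ \cite{CT}. The total energy of a K3 surface is a topological constant. Select disjoint balls of energy $\epsilon_0$ in increasing order of radius. Their centers form a set $S\subset X$ of bounded cardinality with
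\[
|\Rm|\le C\,d(\,\cdot\,,S)^{-2}.
\]
We write $S_i$ for these sets and $S_\infty$ for their limit. Away from $S_\infty$, the universal covers of small balls subconverge smoothly, and the limit space is locally the quotient by the limit of the deck transformations \cite{CFG}.

\smallskip\noindent
{\bf (F2)} A four-dimensional limit $Y$ is a hyperK\"ahler orbifold with finitely many singular points, and the convergence is smooth away from them. Large compact domains of the minimal resolution $\tilde Y$ embed in $X_i$, and the rescaled periods converge on them \cite{And89,BKN,Ban,Kro}.

\smallskip\noindent
{\bf (F3)} A three-dimensional limit is a flat orbifold $\R^3/\Gamma$ with $\Gamma\subset\R^3\rtimes\{\pm1\}$. Its singular points belong to $S_\infty$. Away from $S_\infty$ the local covers converge to flat space, on which the limit group acts by translations along a line \cite[\S\S3, 4]{SZ}.

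\smallskip\noindent
{\bf (F4)} A noncompact four-dimensional limit is either flat or has a single end, of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$. See \cite[Theorem 1.2]{SZ}, and \cite[\S7]{SZ} for its use on orbifold limits. The orders of volume growth are $4,3,2,2,1,\frac43$ respectively. The injectivity radius tends to zero along the starred ends only. In all cases the curvature is bounded, and the injectivity radius at large distance $r$ is at least $cr^{-1/3}$. A smooth non-flat limit has positive Euler number \cite[\S7]{SZ}.

\smallskip\noindent
{\bf (F5)} For a smooth non-flat ALE space, $H_2$ is an irreducible ADE root lattice, and the space is determined by its periods \cite{Kro}. A smooth ALF space has type $A_{k-1}$ or $D_k$ with $k\ge0$, and it is determined by its periods and its asymptotic circle length \cite{Min11,CC2}.

Topologically, type $A_{k-1}$ is a circle fibration over $\R^3$ with $k$ degenerate fibers. These are points, called {\it nuts}. Type $D_k$ is a circle fibration with $k$ nuts over $(\R^3\setminus\text{ball})/\pm1$, filled in by the Atiyah--Hitchin manifold, which retracts to $\R\PP^2$ \cite{Sen,SS,CC2}. We count $\R^3\times S^1$ and $(\R^3\times S^1)/\pm1$ as ALF.

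\begin{Lem}\label{orb}
The statements of {\rm(F5)} hold for ALE and ALF orbifolds, with topology and periods taken on the minimal resolution.
\end{Lem}

\begin{proof}
Resolve in one complex structure. Modify the K\"ahler form near the singular points so that the exceptional curves have small positive area. The Ricci potential then has compact support. The noncompact Calabi--Yau theorem (\cite{Joy}, \cite[Chapter 4]{Hein10}, see also \cite{Auv}) corrects this form to a Ricci-flat one by a decaying potential. So the resolution is a smooth ALE or ALF space with the same asymptotics.

Suppose two orbifolds have the same periods and circle length. Choose the same small areas for both. By (F5) the two smooth spaces are isomorphic, and the isomorphism matches the exceptional curves. The two orbifold K\"ahler forms then differ by $\ddb$ of a bounded function which tends to zero at infinity. They have the same volume form, so they agree by the comparison principle.
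\end{proof}

\section{Uniform comparison with the semi-flat metric}

In this section $\pi\colon X\to\PP^1$ is any elliptic K3 surface, and $\omega$ is a Ricci-flat K\"ahler form for which the fibers have area $1$. Over a disc of regular values, the flows of the periods define a holomorphic action of $(\R/\Z)^2$ by fiberwise translations. This action preserves $\Omega$, hence $\omega^2$. Let $\bar\omega$ be the average of $\omega$. It is a well-defined K\"ahler form on the union $X^\circ$ of the smooth fibers. Put
\[
\eta=\tfrac12\pi_*(\bar\omega^2-\omega^2),\qquad \osf=\bar\omega-\pi^*\eta .
\]
Then $\osf$ is invariant and positive on the fibers, and $\osf^2=\omega^2$. So it is a semi-flat K\"ahler form in the sense of \cite{GW}. Let $\lambda\ge1$ and $\lambda^{-1}$ be the eigenvalues of $\omega$ with respect to $\osf$.

Let $u$ be the ratio of the restrictions of $\omega$ and $\osf$ to the fibers. As the volume forms agree, $u$ is also the squared operator norm of $d\pi\colon(X,g)\to(\PP^1,g_B)$. We have $\lambda^{-1}\le u\le\lambda$.

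\begin{Thm}\label{key}
There is a universal constant $C_0$ such that
\[
\int_X(\lambda+\lambda^{-1}-2)\,d\!\vol\le C_0 .
\]
\end{Thm}

\begin{proof}\setcounter{Step}{0}
\begin{Step}[The potential]
On each smooth fiber solve $\ddb\varphi=\omega-\bar\omega$ with $\int\varphi\,\bar\omega=0$. The closed real $(1,1)$-form $\theta=\omega-\bar\omega-\ddb\varphi$ on $X^\circ$ vanishes on the fibers and has average zero. We show that $\theta=0$.

Write $\Omega=ds\wedge dw$ locally. Then $\iota_{\partial/\partial\bar w}\theta=f\,ds$, and $d\theta=0$ gives $\partial f/\partial w=0$. So $f$ is constant on each fiber, and it vanishes because its average does. Thus $\theta$ is horizontal and closed. It is therefore pulled back from the base, and so equals its average, which is zero.
\end{Step}

\begin{Step}[A subharmonic function]
Define
\[
E(b)=-\int_{F_b}\varphi\,\omega=\int_{F_b}\sqrt{-1}\,\partial\varphi\wedge\bar\partial\varphi\ \ge0 .
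\]
By averaging, $\pi_*(\omega\wedge\bar\omega)=\pi_*(\bar\omega^2)$. Therefore
\[
\ddb E=\pi_*\bigl((\bar\omega-\omega)\wedge\omega\bigr)=2\eta .
\]
On the other hand $\omega\wedge\osf-\omega^2=(\lambda+\lambda^{-1}-2)\,d\!\vol$, and the push-forward of the left side is $2\eta-\eta=\eta$. Hence $\eta\ge0$, the function $E$ is subharmonic off the discriminant, and the integral in the theorem equals $\int\eta$.
\end{Step}

\begin{Step}[The poles of $E$]
The Green function of a flat torus of unit area is at most $C(\im\tau+\log^+|z|^{-1})$. Up to a constant factor, $E(b)$ is its double integral against the probability density $u$. Hence
\[
E(b)\le C\bigl(\im\tau(b)+\log\sup\nolimits_{F_b}u\bigr)
\]
with $C$ universal.

Let $s=0$ be a singular fiber of Euler number $m$. By Kodaira's classification, $\im\tau\le\frac m{2\pi}\log|s|^{-1}+O(1)$ and $g_B=O(|s|^{-2})|ds|^2$. The function $|ds|_g$ is bounded near this fiber, so $u=O(|s|^{-2})$. It follows that
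\[
E\le C(m+2)\log|s|^{-1}+O(1).
\]
The term $O(1)$ depends on $X$, but the coefficient of the logarithm does not.

The mean of $E$ over $|s|=e^{-t}$ is convex in $t$, so its derivative is at most $C(m+2)$. By Stokes' theorem, $\int\eta\le C'\sum(m+2)$, where the sum is over the singular fibers. This sum is at most $72$.\qedhere
\end{Step}
\end{proof}

\begin{Lem}\label{image}
The following hold with a universal constant $C$.
\begin{enumerate}[\rm(a)]
\item $\vol B(x,r)\le Cr^2$ for all $x$ and $r$.
\item If $|\Rm|\le r^{-2}$ on $B(x,2r)$, then
\[
\Area_{g_B}\pi(B(x,r))\le Cr^2\bigl(1+\vol B(x,r)^{-1}\bigr).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose $|\Rm|\le r^{-2}$ on $B(y,r)$, and lift the fiber $F$ through $y$ by $\exp_y$ to the ball of radius $r/10$. The lift is a holomorphic curve, so its area is at least $cr^2$. On this ball the multiplicity of $\exp_y$ is at most $Cr^4/\vol B(y,r)$ \cite[\S4]{CGT}. Hence
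\begin{equation}\label{area}
\Area(F\cap B(y,r))\ge c\,r^{-2}\vol B(y,r).
\end{equation}

For (a) we may assume that $r$ is at most the diameter. By (F1), $B(x,r)$ contains a ball of radius comparable to $r$ to which \eqref{area} applies. Now use $\Area(F)=1$ and volume comparison.

For (b), the coarea formula, \eqref{area} and Theorem \ref{key} give
\[
c\,r^{-2}\vol B(x,r)\cdot\Area_{g_B}\pi(B(x,r))\le\int_{B(x,2r)}u\,d\!\vol\le2\vol B(x,2r)+C_0.\qedhere
\]
\end{proof}

\part{Application to the bubbling of K3 surfaces}

\section{Limits at the scale of the fibers}\label{fiberscale}

In this section and the next, $X_i$ is a normalized sequence with $\vol(X_i)\to\infty$, $W$ is a Weierstrass limit, and $\hat g_i=T_i^{-1}g_i$. We identify the bases with $\PP^1$ by the coordinates $s_i$. If $W$ is elliptic, $\tilde W\to B_W$ denotes the minimal resolution of its Weierstrass surface.

\subsection{Convergence of the fibrations}

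\begin{Prop}\label{conv}
For suitable base points, $(X_i,\hat g_i)$ subconverges to a space $Z$, and $\pi_i$ converges locally uniformly to a proper surjection $\pi_\infty\colon Z\to B_W$. A sequence stays at bounded distance from the base points if and only if it lies over $W$.
\begin{enumerate}[\rm(a)]
\item If $W$ is elliptic, then $Z$ is four-dimensional, and its minimal resolution is $(\tilde W,\,ds\wedge dx/y)$.
\item If $W$ is nodal, then $Z$ is a flat $3$-orbifold. The fiber over a zero of $Q$ is a segment joining two singular points. The other fibers are circles of length $1$. Over $B_W^\circ\setminus\pi_\infty(S_\infty)$ we have $u\to1$, and the shortest geodesic loops represent $\gamma$ and have $\hat g_i$-length $(1+o(1))/T_i$.
\end{enumerate}
\end{Prop}

\begin{proof}\setcounter{Step}{0}
Volumes in this proof are taken with respect to $g_i$.

\begin{Step}[Base points]
Fix a small disc $D\Subset B_W^\circ$. The circle-valued moment maps of the torus action for $\osf$ identify $\pi_i^{-1}(D)$ with $D\times(\R/\Z)^2$. In these coordinates the semi-flat metric is the sum of $g_B$ and the flat metric of the fiber. By \eqref{tauT}, for a suitable basis of the periods, it is at most $CT_i$ times the Euclidean metric. Its volume form is comparable to $T_i$ times Lebesgue measure.

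By Theorem \ref{key}, the mean of $\lambda$ on this set is bounded. So the mean $\hat g_i$-length of the straight segments in $D\times[0,1]^2$ is bounded, by the averaging argument of \cite{DPS}. Hence some $\hat g_i$-ball of bounded radius contains half of the volume of $\pi_i^{-1}(D)$. Take its center as base point, and let $Z$ be the limit. By volume comparison and Lemma \ref{image}(a), every $\hat g_i$-ball of fixed radius at bounded distance has volume $\asymp T_i$. In particular $Z$ is four-dimensional if $W$ is elliptic.
\end{Step}

\begin{Step}[Normality]
Let $z\in Z\setminus S_\infty$. By Lemma \ref{image}(b), the image of a $\hat g_i$-ball of small radius $\delta$ near $z$ has bounded area for $T_i^{-1}g_B$. In the nodal case the bound is $C\delta^2$ for large $i$. In the elliptic case $B_W$ has infinite area. So in both cases the image misses half of the area of a fixed compact subset of $B_W^\circ$. It therefore omits three uniformly separated values.

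Apply Montel's theorem on the local covers. We find that $\pi_i$ converges on $Z\setminus S_\infty$ to a map $\pi_\infty$, which is holomorphic on the limit covers. Where $\pi_\infty$ is not locally constant it takes values in $B_W$, by the same area bound and Lemma \ref{base}.

The measures $T_i^{-1}\pi_{i*}d\!\vol$ have bounded density near $\bar D$. Small neighborhoods of $S_\infty$ have small volume compared with $T_i$, by Lemma \ref{image}(a). So Step 1 shows that $\pi_\infty$ is nonconstant near some point with value in $\bar D$.
\end{Step}

\begin{Step}[Extension over $S_\infty$]
If $W$ is elliptic, then $Z\setminus S_\infty$ is connected, and $\pi_\infty$ extends to $Z\to B_W$ by Hartogs' theorem.

Let $W$ be nodal, and consider a point whose value lies in $B_W^\circ$. Let $da$ be the period of $\gamma$, so that $g_B=\im\tau\,|da|^2$. In the limit, $da$ is a constant multiple of $ds/\sqrt Q$. Since $T_i\to\infty$, Theorem \ref{key} gives $u\to1$ in measure, and hence smoothly on the local covers. So on the limit cover the holomorphic function $a$ is a Riemannian submersion to $\C$. By Bochner's formula $da$ is parallel, and the cover is flat.

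Deck transformations preserve $a$, whose local level sets are connected discs. So a short loop is homotopic to a short loop in a fiber. For $\hat g_i$, the flat metric of that fiber has width $(1+o(1))/T_i$ along $\gamma$ and length $1+o(1)$ across it. The short loops are therefore the multiples of $\gamma$, and $Z$ is three-dimensional.

By (F3), $Z=\R^3/\Gamma$. Thus $Z\setminus S_\infty$ is connected and $\pi_\infty$ is nowhere locally constant. Off a set of codimension two, it is a Riemannian submersion to the complete metric $|da|^2$ on $B_W$. Hence it is Lipschitz and extends to $Z$.

In both cases the convergence is uniform near $S_\infty$. Indeed, let $N_i$ be a small ball about a point of $S_\infty$, so that $\pi_i(\partial N_i)$ lies in a small closed disc $D'$. The set $\pi_i(N_i)\setminus D'$ is open and closed in $\PP^1\setminus D'$. If it were nonempty, $N_i$ would contain every fiber over $\PP^1\setminus D'$, because the fibers are connected. This contradicts Lemma \ref{image}(a).
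\end{Step}

\begin{Step}[Fibers stay bounded]
Consider fibers of $\pi_i$ over a compact subset of $\pi_\infty(Z)\cap B_W^\circ\setminus\pi_\infty(S_\infty)$. They meet a bounded set, and we claim that they are contained in one.

In the nodal case, $u\to1$ on their bounded parts, and their flat metrics have bounded diameter. This proves the claim. In the elliptic case, a fiber which leaves every bounded set crosses an end of $Z$. By (F4) and the monotonicity formula, it has area at least $cr^{-1/3}$ between the distances $r$ and $r+1$. The sum over $r$ diverges, whereas the total area is $1$.
\end{Step}

\begin{Step}[Properness]
The set $\pi_\infty(Z)$ is open and connected. Its complement contains no continuum with more than one point, since otherwise $Z$ would carry a nonconstant bounded harmonic function. So each point of $B_W$ lies in a Jordan domain $D''\Subset B_W$ whose boundary is as in Step 4.

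The domain $\pi_i^{-1}(D'')$ then has bounded boundary, and its volume is $O(T_i)$ by Lemma \ref{base}. If it contained a point at large distance $R$, volume comparison from that point would give it volume at least $cRT_i$. Hence it is bounded. So preimages of compact subsets of $B_W$ are bounded, and $\pi_\infty$ is proper and surjective.
\end{Step}

\begin{Step}[Identification]
In the nodal case, $a$ lifts to a linear function on $\R^3$. A general fiber of $\pi_i$ meets each small ball in a single annulus, so it converges to a single circle of length $1$. Thus $B_W$ is the quotient of $\C$ by the induced action of $\Gamma$. Its cone points are the zeros of $Q$, which proves (b).

In the elliptic case, $\tilde Z\to B_W$ is a proper elliptic fibration with a nowhere vanishing holomorphic $2$-form. So it is relatively minimal and has no multiple fibers. As the base is noncompact, it has a section. Its period lattices are the limits of those of $X_i$, so its Weierstrass equation is $(G_8,G_{12})$.\qedhere
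\end{Step}
\end{proof}

We obtain a qualitative version of the estimate of Gross and Wilson \cite{GW} which is uniform in the complex structure.

\begin{Cor}\label{uniform}
For each $\delta>0$ there is $R$ with the following property. If $X$ is normalized and $b$ has $h$-distance at least $R$ from the discriminant, then $|u-1|\le\delta$ on $F_b$.
\end{Cor}

\begin{proof}
Otherwise, a sequence of counterexamples lies over a limit $W$ such that $\Delta_W$ has no zero in $B_W$. Then $B_W\ne\PP^1$, so the volumes tend to infinity.

If $W$ is elliptic, $Z$ is a smooth torus bundle, so it is flat by (F4). Holomorphic tori in a flat K\"ahler manifold are flat, so $u\to1$.

Let $W$ be nodal, and let $D\Subset B_W$ be a disc with general boundary. The domain $\pi_i^{-1}(D)$ has Euler number zero. For $\hat g_i$, its boundary has bounded second fundamental form, bounded ambient curvature, and volume tending to zero. By the Gauss--Bonnet formula its energy tends to zero. By (F1) the curvature is bounded there, so we may take $S_\infty$ to be empty. Then $Z$ is smooth, $Q$ has no zero in $B_W$, and Proposition \ref{conv}(b) gives $u\to1$.
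\end{proof}

\subsection{The ALG, ALG$^*$, ALH and ALH$^*$ bubbles}

Let $W$ be elliptic, and suppose that it has a singular fiber over $B_W$. Then $B_W=\C$, and $G_8$ and $G_{12}$ have degrees at most $4$ and $6$. So $\tilde W$ is a rational elliptic surface minus its fiber at infinity.

The embeddings of (F2) identify $\pi_i^{-1}(K)$ with $\tilde W|_K$ for a large disc $K$. Since $\pi_i$ converges smoothly, they can be chosen to preserve the fibers outside small discs about the singular values. On the homology of these fibers they induce the identification given by the convergence of the period lattices. We call such identifications {\it markings}. The K\"ahler class of $Z$ is the limit of the classes $[\omega_i]$ under these markings. The orbifold $Z$ is obtained from $\tilde W$ by contracting the fiber components on which this class vanishes.

\begin{Prop}\label{unique}
The metric of $Z$ is asymptotically semi-flat, in the sense that $u\to1$ at infinity. Up to a holomorphic fiberwise translation, it is the only K\"ahler metric with this property, the same class and the same volume form. If it is not flat, its type is as stated in Theorem \ref{main}{\rm(ii)}.
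\end{Prop}

\begin{proof}
Corollary \ref{uniform} gives $u\to1$. So $Z$ has the volume growth of the McLean metric. This has order $1$ if the fiber at infinity is $I_0$, order $\frac43$ if it is $I_b$ with $b\ge1$, and order $2$ otherwise \cite{Hein12}. In the last case the fibers become thin exactly for $I_b^*$ with $b\ge1$. By (F4), this determines the type.

Let $\omega'$ be a second such form, and write $\omega'-\omega=d\xi$. We first translate, as in \cite[\S4]{GW}. A holomorphic $1$-form $\alpha$ on $\C$ corresponds under $\Omega$ to a vertical vector field $v_\alpha$. Pulling back $\omega$ by the time-one map of $v_\alpha$ changes the Dolbeault class of $\xi^{0,1}$ by $-[\iota_{v_\alpha}\omega]$. By relative duality, $\alpha\mapsto[\iota_{v_\alpha}\omega]$ is an isomorphism onto $H^0(\C,R^1\pi_*\OO)=H^1(Z,\OO)$. After a translation we thus have $\omega'=\omega+\ddb\psi$.

Put $\Theta=\omega+\omega'$, so that $\ddb\psi\wedge\Theta=0$. The function $\pi_*(\psi\Theta)$ is locally bounded and is harmonic off the discriminant, so it is harmonic. Subtracting half of it from $\psi$, we may assume that $\int_F\psi\,\Theta=0$ on every fiber. Near infinity the flat Laplacian of $\psi$ on the fibers is bounded, so $|\psi|\le C\im\tau$. There we also have the Poincar\'e inequality
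\[
\int_F\psi^2\,\Theta\le C\im\tau\int_F\sqrt{-1}\,\partial\psi\wedge\bar\partial\psi .
\]
Let $D_R$ be the $h$-ball of radius $R$, and let $I(R)$ be the integral of $\sqrt{-1}\,\partial\psi\wedge\bar\partial\psi\wedge\Theta$ over $\pi^{-1}(D_R)$. Integrate by parts against a cut-off function from the base, and use $g_B\asymp\im\tau\cdot h$. For large $R$ we get
\[
I(R)\le C\int_{D_{R+1}\setminus D_R}\Bigl(\int_F\psi^2\,\Theta\Bigr)dA_h\le C'\bigl(I(R+1)-I(R)\bigr).
\]
The middle term grows at most polynomially in $R$. The outer terms force $I$ to grow exponentially unless it vanishes. Hence $\psi=0$.
\end{proof}

\begin{Rem}
The choice of markings affects the limit class only through automorphisms. Two markings differ on $H_2(\tilde W,\Z)$ by a map $x\mapsto w(x)+n(x)e$, where $n\in H^2(\tilde W,\Z)$ and $n(e)=0$. Here $w$ is an automorphism of the root lattices of the singular fibers which is trivial on their discriminant groups, so it lies in the Weyl group. Since $H^2(\tilde W,\OO)=0$, the class $n$ comes from a line bundle of degree zero on the fibers. So the map is induced by a translation, composed with reflections in fiber components. Each orbit of these reflections contains only one class which is nonnegative on all fiber components.
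\end{Rem}

\section{The ALF bubbles}\label{ALF.sec}

In this section $W$ is nodal and $\epsilon_i=1/T_i$. Lengths are measured by $\hat g_i$, so that the length $\epsilon_i$ is the length $T_i^{-1/2}$ for $g_i$. Let $\ell(x)$ be the length of the shortest geodesic loop at $x$. Such loops were used to study ALF ends in \cite{Min10}.

\subsection{The length of the circle}

\begin{Prop}\label{descent}
Let $x_i$ lie over $W$. If $\epsilon_i\ll r_i\ll1$, the limit at $x_i$ at scale $r_i$ is $\R^3$ or $\R^3/\pm1$. At scale $\epsilon_i$ it is an ALF orbifold with asymptotic circle length $1$.
\end{Prop}

\begin{proof}\setcounter{Step}{0}
We may add $x_i$ to $S_i$.

\begin{Step}[The first non-collapsed scale]
Call $r$ {\it good} if $B(x_i,r)$ is $\delta r$-close to a ball of radius $r$ in $\R^3$ or $\R^3/\pm1$. We fix $\delta$ so small that two conditions hold. First, a limit containing such a ball has dimension at least three. Second, no tangent cone $\C^2/G$ of a four-dimensional limit has such a ball at its vertex. This is possible by semicontinuity of the dimension, and because the ADE type of $G$ has rank at most $19$.

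By Proposition \ref{conv} there is $r_0$ such that every compact interval in $(0,r_0]$ eventually consists of good radii. Let $\rho_i$ be the infimum of the $r$ such that all radii in $[r,r_0]$ are good. Then $0<\rho_i\ll1$.

Take a limit at a scale $r_i$ with $\rho_i\le r_i\ll1$. If it is three-dimensional, then it is flat by (F3), and its asymptotic cone is three-dimensional too. So it is $\R^3$ or $\R^3/\pm1$. This is impossible for $r_i=\rho_i$, by minimality. If it is four-dimensional, then $r_i/\rho_i$ is bounded, by the choice of $\delta$.

Hence the limit is $\R^3$ or $\R^3/\pm1$ whenever $\rho_i\ll r_i\ll1$, and at scale $\rho_i$ it is a four-dimensional orbifold $Y$. The asymptotic cones of $Y$ are limits of the first kind, so $Y$ is ALF by (F4). It remains to show that its circle length is $\lim\epsilon_i/\rho_i$.
\end{Step}

\begin{Step}[Reduction to necks]
The distances from $x_i$ to the other points of $S_i$ determine finitely many scales
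\[
1=r_i^{(0)}\gg r_i^{(1)}\gg\cdots\gg r_i^{(n)}=\rho_i .
\]
At each scale but the last, the limit is a flat orbifold, and it is connected away from $S_\infty$. By (F3), the oscillation of $\log\ell$ on compact subsets of this complement tends to zero. At the first scale, $\ell/\epsilon_i\to1$ by Proposition \ref{conv}(b). So it suffices to show that $\log\ell$ has small oscillation on each neck
\[
Rr_i^{(k+1)}\le d(x_i,\,\cdot\,)\le r_i^{(k)}/R
\]
when $R$, and then $i$, is large.

At every scale, such a neck is close to an annulus about the vertex of $\R^3$ or $\R^3/\pm1$, and its local covers are smoothly close to flat space. The function $\ell$ is smooth there, being the displacement of the generator $\sigma$ of the local deck group. Mollifying the distance from $x_i$, we obtain a function $t$ with
\[
\bigl||\nabla t|-1\bigr|+|t\Delta t-2|+t|\nabla\log\ell|+\ell/t\le\kappa .
\]
Here $\kappa$ is as small as we wish, and $\Delta$ denotes the Laplacian in this step and the next two. We may take the neck to be $\{t_0\le t\le t_1\}$. The gradient bound gives $\ell/t\le C\kappa(t_0/t)^{1/2}$.
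\end{Step}

\begin{Step}[An approximate Gibbons--Hawking equation]
Rescale so that $t=1$ at a given point. On the local cover put $K(x)=\exp_x^{-1}(\sigma x)$, so that $|K|=\ell$. An isometry is determined by its $1$-jet, so $K=O(\ell)$ in every $C^k$. Since $\sigma^*\omega_a=\omega_a$, Taylor's formula gives $\mathcal L_K\omega_a=O(\ell^2)$ in every $C^k$.

Suppose for a moment that $\mathcal L_K\omega_a=0$. Then $\nabla K$ is an anti-self-dual $2$-form and $\nabla^*\nabla K=0$. These identities give $\Delta|K|^2=2|\nabla K|^2$ and $|\nabla|K|^2|^2=|K|^2|\nabla K|^2$, and hence $\Delta|K|^{-2}=0$. In our situation the same computation has relative error $O(\ell)$. Undoing the rescaling, we find that $f=-2\log\ell$ satisfies
\begin{equation}\label{GH}
\bigl|\Delta f+|\nabla f|^2\bigr|\le C\ell\,t^{-3}.
\end{equation}
\end{Step}

\begin{Step}[A barrier]
Put $\beta=\sqrt\kappa\,(t_0/t)^{1/2}$. For small $\kappa$ we have $\Delta\beta\le-\frac15\beta t^{-2}$. The right side of \eqref{GH} is at most $C\sqrt\kappa\,\beta t^{-2}$. At a critical point of $f\pm\beta$, the same bound holds for $|\nabla f|^2=|\nabla\beta|^2$. So $f+\beta$ has no interior minimum, and $f-\beta$ has no interior maximum.

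On $t=t_0$ we have $|\nabla f|\le2\kappa/t_0$, which is much smaller than $|\nabla\beta|$. So $f+\beta$ decreases into the neck and $f-\beta$ increases into it. The minimum of $f+\beta$ and the maximum of $f-\beta$ are therefore attained on $t=t_1$. There $f$ has oscillation $O(\kappa)$. Hence $f$ has oscillation $O(\sqrt\kappa)$ on the whole neck, however long the neck is.\qedhere
\end{Step}
\end{proof}

\subsection{The bubbles in terms of the periods}

Let $b\in B_W$, and let $m$ be the order of $\Delta_W$ at $b$. Put $U_i=\pi_i^{-1}(D)$ for a small disc $D$ about $b$. Let $M_i$ be the lattice $H_2(U_i,\Z)/\Z e$, modulo torsion. We call $b$ {\it cyclic} if $Q(b)\ne0$, and then put $k=m$. We call it {\it dihedral} if $Q(b)=0$, and then put $k=m-2$.

We will see that $k\ge0$ and that
\begin{equation}\label{lattice}
M_i=\Bigl\{\sum_{j=1}^kn_j\varepsilon_j\ \Big|\ \sum n_j=0\Bigr\}
\quad\text{or}\quad
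M_i=\Bigl\{\sum_{j=1}^kn_j\varepsilon_j\ \Big|\ \sum n_j\in2\Z\Bigr\}
\end{equation}
in the two cases, where $n_j\in\Z$ and $\varepsilon_j\cdot\varepsilon_l=-\delta_{jl}$. These are the lattices $A_{k-1}$ and $D_k$. Such coordinates are unique up to order and signs, except for $D_4$. In that case we require that $\varepsilon_j$ represent $\gamma$ in $M_i^*/M_i=H_1(F,\Z/2)$.

Choose points $p_1,\dots,p_k\in\R^3/\Z P(e)$, depending on $i$, with
\[
P\Bigl(\sum n_j\varepsilon_j\Bigr)=\sum n_jp_j\qquad\text{on }M_i .
\]
Here $P$ denotes the periods of $g_i$. The points are unique up to a common translation, which in the dihedral case has order at most two. A {\it cluster} is a maximal set of these points at mutual distance $O(1/T_i)$. In the dihedral case we take the points up to sign.

\begin{Thm}\label{ALF}
The limits of $(X_i,T_ig_i)$ at base points converging to $b$, other than $\R^3\times S^1$, are exactly the following ALF orbifolds of circle length $1$. Each occurs once, up to a bounded change of base points.
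\begin{enumerate}[\rm(a)]
\item If $b$ is dihedral, each of the two points $p\in\R^3/\Z P(e)$ with $2p=0$ gives an orbifold of type $D_{k'}$. Here $k'\ge0$ is the number of the $p_j$ within $O(1/T_i)$ of $p$. Its periods are given by $\varepsilon_j\mapsto\lim T_i(p_j-p)$.
\item Every other cluster, of $k'$ points, gives an orbifold of type $A_{k'-1}$. Its periods are given by $\varepsilon_j-\varepsilon_l\mapsto\lim T_i(p_j-p_l)$.
\end{enumerate}
\end{Thm}

By Lemma \ref{orb}, these data determine the metrics. For instance, a cluster of one point gives the Taub--NUT space.

\begin{proof}\setcounter{Step}{0}
\begin{Step}[The topology of $U_i$]
Group the points of $S_i\cap U_i$ which are at distance $O(\epsilon_i)$ from each other. By Proposition \ref{descent}, each group gives an ALF limit at scale $\epsilon_i$. A large compact part of its resolution embeds in $U_i$, and we call it a {\it core}. At base points much farther than $\epsilon_i$ from $S_i$, the limit is smooth and flat, so it is $\R^3\times S^1$. In particular $\ell/\epsilon_i$ is close to $1$ outside large cores.

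Outside the cores, $U_i$ is close to a flat $3$-manifold at the scale of the distance to $S_i$. By \cite{CFG}, the local circle fibrations can be patched to a single one, with fibers close to the shortest loops. Near $\partial U_i$ we take its fibers to be the circles $\gamma$.

Now pass through the finitely many scales determined by $S_i$. The cone does not change along a neck. So each singular point of $Z$ leads to exactly one dihedral core, and all the other cores are cyclic. The base of the fibration is $\pi_\infty^{-1}(D)$ with one small ball removed for each core. Note that $\pi_\infty^{-1}(D)$ is a solid torus if $b$ is cyclic, and a solid torus modulo $\pm1$ if $b$ is dihedral.

Fill in the cores by (F5) and Lemma \ref{orb}. Then $U_i$ is a circle fibration with nuts, with two Atiyah--Hitchin pieces added in the dihedral case. Each nut and each such piece contributes $1$ to $\chi(U_i)=m$. So there are $k$ nuts.

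By the Mayer--Vietoris sequence, $H_2(U_i,\Z)$ is generated, modulo torsion, by $e$ and by the spheres lying over arcs between nuts. In the dihedral case we draw these arcs in the double cover, where each nut has a mirror image. An arc from the $j$-th nut to the $l$-th gives $\varepsilon_j-\varepsilon_l$, and an arc to the mirror image of the $l$-th gives $\varepsilon_j+\varepsilon_l$. This proves \eqref{lattice}. The class $\varepsilon_j$ is represented by the disc over an arc from the $j$-th nut to the boundary. This disc has boundary $\gamma$, as required for $D_4$.
\end{Step}

\begin{Step}[Periods measure distances]
A fixed cycle in a core has periods $O(1/T_i)$. After multiplication by $T_i$, they converge to the periods of the limit. So nuts in one core give points in one cluster, and nuts in a dihedral core have $2p_j=O(1/T_i)$.

Conversely, take two nuts, or a nut and a mirror image, at distance $r_i\gg\epsilon_i$. Join them by an arc in the class of a shortest path, avoiding the other cores. Following the successive flat limits, we can choose the arc so that its part within distance $t\ge\epsilon_i$ of an end has length at most $Ct$. The parts of the corresponding sphere within $\delta r_i$ of the ends then have $\hat g_i$-area at most $C\delta\epsilon_ir_i$.

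On the remaining part, the limit at scale $r_i$ is flat. There the contractions of the $\omega_a$ with the unit tangent to the circles form a parallel orthonormal coframe of $\R^3$. So, to leading order, the $\hat g_i$-periods of this part are $\epsilon_i$ times the displacement vector. Let $\delta\to0$ and return to $g_i$, which multiplies periods by $1/\epsilon_i$. We find that $P$ of the sphere equals the displacement vector, up to an error $o(r_i)$.

The displacement is the shortest one in a solid torus whose circle has length $1$. So $p_j\mp p_l$ has size $(1+o(1))r_i\gg1/T_i$ in $\R^3/\Z P(e)$. Hence the clusters are exactly the sets of nuts in the cores. Also, $2p_j=O(1/T_i)$ holds only for nuts in dihedral cores.\qedhere
\end{Step}
\end{proof}

The computation in Step 2 also applies to the tori over closed paths. It shows that the translations in $\Gamma$, where $Z=\R^3/\Gamma$, are the limits of the periods of those tori. So $Z$, too, is determined by the periods.

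\section{The remaining scales and the curvature}

\subsection{The ALE bubbles}

Here $X_i$ is any normalized sequence. Let $Y$ be a four-dimensional limit at a scale $\rho_i$. By Lemma \ref{image}(a), $\rho_i$ is bounded. Let $\Lambda_i\subset H_2(X_i,\Z)$ be the image of $H_2(\tilde Y,\Z)$.

\begin{Prop}\label{ALE}
Let $r_i\ll\rho_i$. The roots $\delta\in\Lambda_i$ with $|P(\delta)|=O(r_i^2)$ form a finite root system. Consider its irreducible components on which $\lim r_i^{-2}P$ is not identically zero. They correspond bijectively to the non-flat limits at scale $r_i$ whose base points converge in $Y$. Each such limit is the ALE orbifold with that root system and with periods $\lim r_i^{-2}P$. The other limits at these base points are flat cones.
\end{Prop}

\begin{proof}
By volume comparison, such a limit $Y'$ has Euclidean volume growth, so it is ALE. By Lemma \ref{orb}, $H_2(\tilde Y',\Z)$ is zero or an irreducible root lattice, and $Y'$ is flat exactly when its periods vanish. Its roots lie in $\Lambda_i$ and have periods $O(r_i^2)$. Limits whose base points are at distance $\gg r_i$ have orthogonal lattices. So it suffices to show that every root $\delta$ as in the statement belongs to some $Y'$.

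In the complex structure given by the direction of $P(\delta)$, the class $\delta$ is represented by an effective curve of area $|P(\delta)|$. Consider a connected component of this curve which meets a large bounded part of $Y$. At distance at least $r_i$ from the finite set $S_i$, the geometry there is bounded at scale $r_i$. So, by the monotonicity formula, the component has diameter $O(r_i)$. Its class therefore belongs to the lattice of some $Y'$.

The sum of the remaining components lies in $\Lambda_i$ and is orthogonal to $\Lambda_i$. It is thus an isotropic class of area less than $1$, so it is zero. Finally, the lattices of the $Y'$ are even and negative definite, so a root is not an orthogonal sum of nonzero classes in them. Hence there is only one component.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Lemma \ref{exist} provides $W$. Item (ii) is Propositions \ref{conv} and \ref{unique}. Item (iii) is Propositions \ref{conv} and \ref{descent} together with Theorem \ref{ALF}. Item (iv) follows by applying Proposition \ref{ALE} to the limit at scale $T_i^{-1/2}$. If $\Delta_W$ has no zero in $B_W$, that limit is smooth and flat, by the proof of Corollary \ref{uniform}. This gives the last assertion of the theorem.

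It remains to prove (i). Put $b_i=\pi_i(x_i)$, so that $T(b_i)\ll r_i^2$. Let $b_i'$ be at $g_B$-distance $O(r_i)$ from $b_i$, or be the image of a point at distance $O(r_i)$ from $x_i$. We claim that $T(b_i')\ll r_i^2$. Otherwise, Lemma \ref{base} or Proposition \ref{conv} shows that $b_i$ lies over the Weierstrass limit at $b_i'$. Then $T(b_i)\asymp T(b_i')$, which is a contradiction.

By the same two results, an $h$-ball of fixed radius about such a point $b'_i$ has $g_B$-diameter $o(r_i)$, and its preimage has diameter $o(r_i)$. Now fix $\delta>0$. By Corollary \ref{uniform}, outside at most $24$ $h$-balls of radius $R(\delta)$, the map $\pi_i$ changes horizontal lengths by a factor between $1-\delta$ and $1+\delta$. Projecting and lifting paths, we see that $\pi_i$ changes distances of size $O(r_i)$ by $O(\delta r_i)+o(r_i)$. Since $\delta$ is arbitrary, $\pi_i$ is a pointed Gromov--Hausdorff approximation at scale $r_i$. It pushes the volume forward to the McLean area, by definition. \qed

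\subsection{Proof of Theorem \ref{curv}}

It suffices to prove the comparison along a subsequence of an arbitrary normalized sequence. Let $\rho_i^{-2}$ be the maximum on the right side.

First, $T(b_i)\le CT(X_i)$ for every sequence $b_i$. To see this, surround the zeros of $\Delta_i$ by small discs in the bases of their Weierstrass limits. On the boundaries of these discs, $\log|j|\le CT(X_i)$. Outside the discs $j$ is holomorphic, so the same bound holds there. Now apply \eqref{tauT} and Lemma \ref{base} to the limit at $b_i$.

By Theorem \ref{main}, or by Lemma \ref{short} if the volumes are bounded, every limit at scale $\rho_i$ is therefore four-dimensional. It has no singular point, because no root has period $o(\rho_i^2)$. So the convergence is smooth at all base points. This gives $|\Rm|\le C\rho_i^{-2}$ and $\inj\ge c\rho_i$.

Next, some limit at scale $\rho_i$ is not flat. If $\rho_i^{-2}\asymp T(X_i)$, take a Weierstrass limit at a singular fiber which realizes $T(X_i)$. We obtain a smooth limit with positive Euler number and less than Euclidean volume growth, and such a manifold is not flat. Otherwise, some root is represented by a curve of area $\rho_i^2$. The limits along this curve contain a cycle of negative square, so one of them is not flat.

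A complete non-flat Ricci-flat manifold has finite injectivity radius, by the splitting theorem. So we also have $\max|\Rm|\ge c\rho_i^{-2}$ and $\inj\le C\rho_i$. \qed

\section{Type II degenerations revisited}

We specialize to the degeneration of Weierstrass equations studied in \cite[\S\S3, 4]{Od}. Suppose that for a normalized sequence, in suitable coordinates,
\begin{equation}\label{II}
(g_8,g_{12})\to(3c^2s^4,\ c^3s^6),\qquad c\ne0 .
\end{equation}
The torus swept out by $\gamma$ over the circle $|s|=1$ then has a period comparable to that of $e$.

For points $b_i\to0$, we can carry out the last step of Lemma \ref{exist} with a translation in place of the rotation. The limit is then a pair of polynomials of degrees $4$ and $6$, with leading coefficients $3c^2$ and $c^3$. There are three possibilities, and they are the three kinds of components in \cite[\S3]{Od}.
\begin{itemize}
\item[($\mathbb A$)] $W$ is nodal, and $Q$ is the square of a linear polynomial.
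\item[($\mathbb D$)] $W$ is nodal, and $Q$ is a square-free quadratic polynomial.
\item[($\mathbb E$)] $W$ is elliptic, with a fiber $I_b$, $b\ge1$, at infinity.
\end{itemize}
A limit of type $\mathbb D$ or $\mathbb E$ contains all four zeros of $g_8$ which tend to $0$, and a limit of type $\mathbb A$ contains none of them. So there is exactly one limit of type $\mathbb D$ or $\mathbb E$ near $0$, and likewise one near $\infty$. We call these two limits the {\it ends}. Theorem \ref{main} now gives the following.

\begin{Cor}
Assume \eqref{II}. An end of type $\mathbb E$ carries exactly one ALH$^*$ orbifold. An end of type $\mathbb D$ carries exactly four dihedral ALF orbifolds. Every other non-flat four-dimensional limit is a cyclic ALF orbifold or an ALE orbifold.
\end{Cor}

In particular, no ALH or ALH$^*$ instanton arises from an end of type $\mathbb D$ in this situation. Compare the expectation in the last remark of \cite{Od}.

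Finally, write $\Delta_i=\sum d_js^j$, and consider the substitutions $s=\rho s'$ which preserve the limit \eqref{II}. For them, \eqref{T.def} becomes
\[
T_i(\rho)=\frac1{2\pi}\min_j\bigl(-\log|d_j|+(12-j)\log\rho\bigr).
\]
Up to normalization and passage to the limit, this piecewise linear function of $\log\rho$ is the density invariant $V$ of \cite{Od}. By Theorem \ref{ALF}, the cyclic ALF bubbles in this range sit at its bends, and their circles have length $(1+o(1))\,T_i(\rho)^{-1/2}$.

\begin{thebibliography}{HSVZ22}
\small

\bibitem[And89]{And89}
M.~Anderson, Ricci curvature bounds and Einstein metrics on compact manifolds, J. Amer. Math. Soc. 2 (1989), 455--490.

\bibitem[And92]{And92}
M.~Anderson, The $L^2$ structure of moduli spaces of Einstein metrics on $4$-manifolds, Geom. Funct. Anal. 2 (1992), 29--89.

\bibitem[Auv12]{Auv}
H.~Auvray, From ALE to ALF gravitational instantons, arXiv:1210.1654.

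\bibitem[Ban90]{Ban}
S.~Bando, Bubbling out of Einstein manifolds, Tohoku Math. J. 42 (1990), 205--216 and 587--588.

\bibitem[BKN89]{BKN}
S.~Bando, A.~Kasue, H.~Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, Invent. Math. 97 (1989), 313--349.

\bibitem[dBS23]{dBS}
M.~de Borbon, C.~Spotti, Some models for bubbling of (log) K\"ahler--Einstein metrics, arXiv:2309.03705.

\bibitem[CFG92]{CFG}
J.~Cheeger, K.~Fukaya, M.~Gromov, Nilpotent structures and invariant metrics on collapsed manifolds, J. Amer. Math. Soc. 5 (1992), 327--372.

\bibitem[CGT82]{CGT}
J.~Cheeger, M.~Gromov, M.~Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Differential Geom. 17 (1982), 15--53.

\bibitem[CT06]{CT}
J.~Cheeger, G.~Tian, Curvature and injectivity radius estimates for Einstein $4$-manifolds, J. Amer. Math. Soc. 19 (2006), 487--525.

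\bibitem[CC15]{CC2}
G.~Chen, X.~Chen, Gravitational instantons with faster than quadratic curvature decay (II), arXiv:1508.07908.

\bibitem[CC16]{CC3}
G.~Chen, X.~Chen, Gravitational instantons with faster than quadratic curvature decay (III), arXiv:1603.08465.

\bibitem[CVZ20]{CVZ}
G.~Chen, J.~Viaclovsky, R.~Zhang, Collapsing Ricci-flat metrics on elliptic K3 surfaces, Comm. Anal. Geom. 28 (2020), 2019--2133.

\bibitem[CN12]{CN}
T.~Colding, A.~Naber, Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications, Ann. of Math. 176 (2012), 1173--1229.

\bibitem[DPS93]{DPS}
J.-P.~Demailly, T.~Peternell, M.~Schneider, K\"ahler manifolds with numerically effective Ricci class, Compositio Math. 89 (1993), 217--240.

\bibitem[Fos19]{Fos}
L.~Foscolo, ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface, J. Differential Geom. 112 (2019), 79--120.

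\bibitem[GW00]{GW}
M.~Gross, P.~M.~H.~Wilson, Large complex structure limits of K3 surfaces, J. Differential Geom. 55 (2000), 475--546.

\bibitem[Hein10]{Hein10}
H.-J.~Hein, On gravitational instantons, Ph.D. thesis, Princeton University, 2010.

\bibitem[Hein12]{Hein12}
H.-J.~Hein, Gravitational instantons from rational elliptic surfaces, J. Amer. Math. Soc. 25 (2012), 355--393.

\bibitem[HSVZ22]{HSVZ}
H.-J.~Hein, S.~Sun, J.~Viaclovsky, R.~Zhang, Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface, J. Amer. Math. Soc. 35 (2022), 123--209.

\bibitem[HSZ19]{HSZ}
S.~Honda, S.~Sun, R.~Zhang, A note on the collapsing geometry of hyperk\"ahler four manifolds, Sci. China Math. 62 (2019), 2195--2210.

\bibitem[Huy16]{Huy}
D.~Huybrechts, Lectures on K3 surfaces, Cambridge University Press, 2016.

\bibitem[Joy99]{Joy}
D.~Joyce, Asymptotically locally Euclidean metrics with holonomy $SU(m)$, arXiv:math/9905041.

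\bibitem[Kit19]{Kit}
Y.~Kitabeppu, A sufficient condition to a regular set being of positive measure on RCD spaces, Potential Anal. 51 (2019), 179--196.

\bibitem[Kro89]{Kro}
P.~Kronheimer, The construction of ALE spaces as hyper-K\"ahler quotients, and A Torelli-type theorem for gravitational instantons, J. Differential Geom. 29 (1989), 665--683 and 685--697.

\bibitem[Min10]{Min10}
V.~Minerbe, On the asymptotic geometry of gravitational instantons, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 883--924.

\bibitem[Min11]{Min11}
V.~Minerbe, Rigidity for multi-Taub-NUT metrics, J. Reine Angew. Math. 656 (2011), 47--58.

\bibitem[Mir81]{Mir}
R.~Miranda, The moduli of Weierstrass fibrations over $\PP^1$, Math. Ann. 255 (1981), 379--394.

\bibitem[Od20]{Od}
Y.~Odaka, PL density invariant for type II degenerating K3 surfaces, Moduli compactification and hyperK\"ahler metrics, arXiv:2010.00416.

\bibitem[OO21]{OO}
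Y.~Odaka, Y.~Oshima, Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan--Shalen type, MSJ Memoirs 40, 2021.

\bibitem[OT25]{OT}
Z.~Ouyang, G.~Tian, Compactification of metric moduli space of K3 surfaces, arXiv:2512.13315.

\bibitem[SS21]{SS}
B.~Schroers, M.~Singer, Gravitational instantons as superpositions of Atiyah--Hitchin and Taub--NUT geometries, Q. J. Math. 72 (2021), 277--337.

\bibitem[Sen97]{Sen}
A.~Sen, A note on enhanced gauge symmetries in M- and string theory, J. High Energy Phys. 09 (1997), 001.

\bibitem[SZ24]{SZ}
S.~Sun, R.~Zhang, Collapsing geometry of hyperk\"ahler $4$-manifolds and applications, Acta Math. 232 (2024); arXiv:2108.12991.

\bibitem[Taz25]{Taz}
I.~Tazoe, Bubbling limits of non collapsing polarized K3 surfaces, arXiv:2512.16320.

\end{thebibliography}
\end{document}
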